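\documentclass[twoside]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\lev}{\operatorname{lev}}
\title{Finding Tutte cycles on the Klein bottle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every 4-connected graph in the plane or the projective plane has a Hamiltonian
cycle. We prove that the same holds on the Klein bottle, the only other
non-orientable surface on which it can be true. More generally, every
2-connected graph that is cellularly embedded in the Klein bottle has a
\emph{Tutte cycle}, i.e., a cycle that misses only planar pieces with at most
three attachment points. The proof is constructive and finds the cycle in
polynomial time.
\end{abstract}

\section{Introduction}

A \emph{Tutte path} or \emph{Tutte cycle} is a substitute for a Hamiltonian
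one. It may miss vertices, but every connected piece that it misses has at most
three neighbours. In a plane graph, we also ask that a missed piece containing
a vertex of the outer face has at most two neighbours. Much of what is known
about Hamiltonian cycles on surfaces rests on the following planar results.

\begin{theorem}\label{thm:plane}
Let $G$ be a 2-connected plane graph.
\begin{itemize}
\item[(a)] \textup{(Tutte \cite{Tutte77})} For distinct vertices $x,y$ and an
edge $\alpha$ of the outer face, there is a Tutte path from $x$ to $y$ through
$\alpha$.
\item[(b)] \textup{(Thomas and Yu \cite{TY94}, Sanders \cite{San96})} Any three
edges of the outer face lie on a Tutte cycle.
\end{itemize}
\end{theorem}

Tutte \cite{Tutte56} showed that 4-connected planar graphs are Hamiltonian, and
Thomas and Yu \cite{TY94} extended this to the projective plane. The statement
fails on every surface of negative Euler characteristic, because $K_{4,5}$
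embeds there. This leaves the torus and the Klein bottle; see \cite{Ell96} for
a survey. For the torus it was conjectured by Gr\"unbaum \cite{Gru70} and
Nash-Williams \cite{NW73}. There, 5-connected graphs are Hamiltonian
\cite{TY97} and 4-connected graphs have Hamiltonian paths \cite{TYZ05}.

Less has been published for the Klein bottle. Brunet, Nakamoto and Negami
\cite{BNN99} proved that its 5-connected triangulations are Hamiltonian, and
its 3-connected graphs are known to have 2-walks \cite{BEGMR95}. On the
algorithmic side, planar Tutte paths can be computed in quadratic time
\cite{SS18}, and those of Theorem~\ref{thm:plane}(a) even in linear time
\cite{BK19}. Biedl and Kindermann \cite{BK19} ask whether polynomial time can
be achieved on other surfaces.

In this paper, we settle the case of the Klein bottle.

\begin{theorem}\label{thm:ham}
Every 4-connected graph that embeds in the Klein bottle is Hamiltonian.
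\end{theorem}

This follows from a theorem on Tutte cycles. A \emph{pocket} of a cycle $C$ is
a disc with no vertex of $C$ in its interior, whose boundary meets the graph in
at most three points, all of them vertices of $C$.

\begin{theorem}\label{thm:tutte}
Let $G$ be a 2-connected graph with a cellular embedding in the Klein bottle.
Then $G$ has a cycle $C$ such that every component of $G-V(C)$ lies in a
pocket of $C$. Such a cycle can be found in polynomial time.
\end{theorem}

We cut the surface along a shortest curve and make its vertices the ends of a
system of paths in a M\"obius band. We then remove the band layer by layer. The
idea of removing a boundary path and later rerouting it through the pieces left
over is classical \cite{Tutte77,Tho83,TY94}, and we follow \cite{BK19} in
organizing the induction around corners. The difficulty is that the paths must
glue to a \emph{single} cycle. When the layers reach the crosscap, one vertex
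may be in excess, and covering it changes which ends are joined. The main new
step (Case~3 below) shows that we can choose where this change happens.

\subsection{Preliminaries}

The graphs in the theorems are simple, but auxiliary graphs may have loops and
parallel edges.

\paragraph{Instances and linkages.}
An \emph{instance} is a graph $G$ drawn in a disc, annulus or M\"obius band
$\Sigma$ that meets the boundary only in vertices, called \emph{corners}. Each
corner is either a \emph{terminal} or \emph{soft}. The terminals divide the
boundary into \emph{gaps}, so every soft corner lies in a gap. A
\emph{linkage} is a set of disjoint paths that pair up all terminals and avoid
the soft corners.

Let $Z$ consist of the corners and the vertices of a linkage. A \emph{pocket}
is a closed disc whose interior avoids $Z$ and whose boundary meets $G$ in at
most three points, its \emph{tips}, all of them in $Z$. Two tips may be the
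same vertex, provided that this vertex is not soft. The linkage is
\emph{Tutte} if the vertices outside $Z$ can be covered by pockets with
disjoint interiors. Finding a Tutte linkage only becomes harder if we add an
isolated soft corner (a \emph{dummy}) or an edge at a soft corner, so we do
this freely.

\paragraph{Curves.}
A \emph{curve} may meet $G$ only in vertices, and it may run along the
boundary. Its \emph{length} is the number of its visits to vertices that are
not soft. Edges at soft corners are no obstacle: instead of crossing one, a
curve can detour through the soft corner without changing its length or
homotopy class. We use the following extension of Menger's theorem.

\begin{theorem}[Robertson and Seymour \cite{RS86}]\label{thm:RS}
Consider an instance in a disc and a non-crossing pairing of its terminals.
There is a linkage with this pairing if and only if, for any two gaps, every
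curve between them has length at least the number of pairs that separate them.
\end{theorem}

When we \emph{cut} along a simple curve, its vertices become corners of the
pieces. They are terminals unless they were soft or we say otherwise. If the
curve passes through a terminal $s$, we first attach a pendant edge to $s$
outside $\Sigma$ and let its other end be the terminal. This affects neither
Tutte linkages nor minimum lengths.

Pockets of the pieces are pockets of $\Sigma$, unless two tips are copies of
one soft corner. This exception never occurs below. The side of the pocket
between such tips would be a non-contractible closed curve of length $0$, which
our hypotheses exclude.

\paragraph{M\"obius instances.}
A closed curve in an annulus or M\"obius band has a \emph{class} in
$\pi_1(\Sigma)=\mathbb Z$. In the M\"obius band, a non-contractible simple
closed curve is either a \emph{core} (class $\pm1$) or a \emph{collar} (class
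$\pm2$). A collar cuts the band into a \emph{lower} piece along the boundary
and an \emph{upper} piece, which is again a M\"obius band. The collar is
\emph{trivial} if it visits only corners and the lower piece contains no edge.

A \emph{M\"obius instance} has terminals $s_1,\dots,s_{2k}$ in cyclic order,
where $k\ge1$, and satisfies
\begin{equation}\label{star}\tag{$\star$}
\text{every closed curve of class $c$ has length at least $k|c|$.}
\end{equation}
Splitting a closed curve at its self-intersections gives simple closed curves,
and both classes and lengths add up. So it suffices to check \eqref{star} for
cores and collars.

\paragraph{Pairings.}
Gap $g$ lies between $s_g$ and $s_{g+1}$, with indices modulo $2k$. We need
three kinds of pairings.
\begin{itemize}
\item The \emph{antipodal} pairing $A$ joins $s_i$ to $s_{i+k}$.
\item $A[g]$ joins $s_g$ to $s_{g+1}$ and is antipodal on the remaining $2k-2$
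terminals.
\item For $k\ge2$, $B[g]$ joins $s_g$ to $s_{g+1}$ and $s_{g+2}$ to $s_{g+3}$,
and is antipodal on the remaining $2k-4$ terminals.
\end{itemize}
We call the pairings $A[g]$ and $B[g]$ \emph{good}. Two pairings \emph{fit} if
their union is a single cycle.

\subsection{From M\"obius bands to the Klein bottle}\label{sec:reduction}

We first derive the theorems from three lemmas. The first two are proved in
Section~\ref{sec:moebius}. The third is a short computation, given in
Section~\ref{sec:details}.

\begin{lemma}\label{lem:main}
Suppose that a M\"obius instance has exactly one soft corner, lying in gap $0$,
and let $g\in\{-1,0,1\}$. Then it has a Tutte linkage with pairing $A$ or
$A[g]$.
\end{lemma}

If there is no soft corner, then we can prescribe any gap $g$ by placing a
dummy in it.

\begin{lemma}\label{lem:good}
Consider a M\"obius instance without soft corners. Suppose that $k=1$, or that
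some point of a gap lies on no closed curve of class $\pm1$ and length $k$.
Then there is a Tutte linkage with a good pairing.
\end{lemma}

\begin{lemma}\label{lem:fit}
Every good pairing fits $A$, and also fits $A[g']$ for some gap $g'$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tutte} (existence)]
Let $K$ be the Klein bottle. Let $m$ be the minimum length of a one-sided
closed curve, and let $\ell$ be the minimum length of a simple closed curve
that splits $K$ into two M\"obius bands. Since the embedding is cellular and
$G$ is 2-connected, $m\ge1$ and $\ell\ge2$. In each case below we find Tutte
linkages that glue to one cycle through all vertices of the curve along which
we cut. Their pockets are then pockets of this cycle.

\medskip\noindent\textbf{Suppose that $\ell\ge2m$.}
A one-sided closed curve of length $m$ repeats no vertex and no face, since
otherwise it would contain a shorter one. So it can be drawn as a simple curve
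$\lambda$. Cutting along $\lambda$ gives a M\"obius band with $2m$ terminals,
and gluing back identifies them according to $A$.

Condition \eqref{star} holds with $k=m$. Cores are one-sided in $K$. A collar
that visits both copies of a vertex splits there into two one-sided closed
curves of $K$. Any other collar is simple in $K$ and has length at least
$\ell$.

We now choose $\lambda$ so that Lemma~\ref{lem:good} applies; assume $m\ge2$.
Fix a point $a$ of $\lambda$ inside a face. It has two copies on the boundary
of the band. If $\mu$ is a suitably oriented core through the first copy, then
\[
\pi_1(K,a)=\langle\lambda,\mu\mid\lambda^2=\mu^2\rangle .
\]
Put $h=\lambda^{-1}\mu$. Up to inversion, the closed curves of class $\pm1$
based at the first copy represent $\lambda h$, and those based at the second
copy represent $\lambda^{-1}\mu\lambda=\lambda h^{-1}$. The group
$\langle h\rangle$ is infinite cyclic. It does not depend on $\lambda$, since
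it is the kernel of the map from $\pi_1(K,a)$ to its abelianization modulo
torsion.

Curves of length $m$ represent only finitely many elements of $\pi_1(K,a)$.
Take the largest $j$ such that $\lambda h^j$ is represented by a curve of
length $m$, and use this curve as the new $\lambda$. In the new band, the
closed curves of class $\pm1$ through one of the copies of $a$ represent the
element with exponent $j+1$. Hence they are longer than $m$.
Lemma~\ref{lem:good} gives a good pairing, and this fits $A$ by
Lemma~\ref{lem:fit}.

\medskip\noindent\textbf{Suppose that $\ell=2k<2m$.}
Cut along a splitting curve of length $\ell$. Both sides are M\"obius instances
in which all cores have length at least $k+1$. Apply Lemma~\ref{lem:good} to
one side, take $g'$ from Lemma~\ref{lem:fit}, and apply Lemma~\ref{lem:main} to
the other side with gap $g'$. Both possible outcomes fit.

\medskip\noindent\textbf{Suppose that $\ell=2k+1<2m$.}
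Choose a splitting curve of length $\ell$ whose first side has as few
non-corner vertices as possible and, subject to this, as few edges as possible.
Then every collar of length $\ell$ in the first side is trivial. As $2m>\ell$,
every closed curve of class $\pm2$ and length at most $\ell$ in this side
contains such a collar, and so visits each corner exactly once.

Fix a corner $z$. It has at least two edges in the first side. Otherwise we
could follow the boundary and bypass $z$, going through its neighbour if there
is one, with length at most $\ell$. In the first side, split $z$ into
consecutive terminals $z_1,z_2$ that each receive at least one edge.

The result satisfies \eqref{star} with $k+1$ in place of $k$. Cores have length
at least $m\ge k+1$. A collar of length at most $\ell$ would visit $z$ just
once, and so would miss $z_1$ or $z_2$. The edges at the missed vertex would
lie in its lower piece, which contradicts triviality.

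In the second side, declare $z$ soft and let it lie in gap $0$. Cores and
collars have length at least $m-1\ge k$ and $\ell-1=2k$, respectively. So
Lemma~\ref{lem:main} gives pairing $A$ or $A[1]$ on the other $2k$ corners.
Adding the pair $z_1z_2$ turns either one into a good pairing of the $2k+2$
terminals of the first side. We finish with Lemmas~\ref{lem:fit}
and~\ref{lem:main} as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ham}]
By \cite{Tutte56,TY94} we may assume that $G$ is neither planar nor
projective-planar. Its embedding is then cellular. Take $C$ from
Theorem~\ref{thm:tutte} and suppose that $G-V(C)$ has a component. By
4-connectivity it is the only component, $C$ is a triangle, and the three
vertices of $C$ are the tips of its pocket. But then $G$ is planar.
\end{proof}

\section{Tutte paths in discs and annuli}\label{sec:planar}

We begin with a single path. The next lemma restates
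Theorem~\ref{thm:plane} in terms of corners, and we verify it in
Section~\ref{sec:details}.

\begin{lemma}\label{lem:one}
Suppose that an instance in a disc has two terminals $x,y$, at most three soft
corners, and a linkage. Then it has a Tutte linkage, provided that
\begin{itemize}
\item[(i)] each gap contains at most two soft corners, or
\item[(ii)] the corners are $x,y,d_1,d_2,d_3$ in cyclic order, and every curve
from $d_1$ to $d_3$ that avoids $d_2$ has length at least $2$.
\end{itemize}
\end{lemma}

\paragraph{Peeling.}
Let $x,a,x'$ be consecutive corners, where $a$ is soft and $x,x'$ are
terminals. Let $Q=q_0\dots q_e$ be a path from $x$ to $x'$ through no other
corner. Suppose that $Q$ and the boundary segment $xax'$ bound a disc in which
every $q_i$ shares a face with $a$. Add edges $aq_i$ in this disc, with $aq_0$
and $aq_e$ along the boundary. They divide it into triangles $aq_iq_{i+1}$,
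which may have vertices inside. We call the disc a \emph{fan}.

To \emph{peel} the fan, delete it and contract $Q$ into a new soft corner
$a'$. A curve that ends at $a'$ gives a curve in the original instance that
ends at $a$ and is longer by one.

\begin{lemma}\label{lem:peel}
After peeling, every Tutte linkage of the new instance can be extended, by a
path from $x$ to $x'$, to a Tutte linkage of the original instance.
\end{lemma}
\begin{proof}
Start by adding $Q$ to the linkage. Consider a pocket with tip $a'$. We may
assume that it contains an edge at $a'$, since otherwise we can pull it away
from $a'$. The edges at $a'$ inside the pocket are consecutive. So when we undo
the contraction, the tip becomes a subpath $q_i\dots q_j$, where $q_i$ and
$q_j$ carry the first and last of these edges. Subpaths of different pockets
share at most an end. If $i=j$, then we still have a pocket.

If $i<j$, unite the pocket with the triangles of the fan between $q_i$ and
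$q_j$. This gives a disc whose corners are $q_i,a,q_j$, followed by at most two
other tips. (We treat coinciding tips as distinct.) It contains all edges at
$q_{i+1},\dots,q_{j-1}$. Make $q_i,q_j$ terminals and the other corners soft.
The subpath $q_i\dots q_j$ is a linkage, so by Lemma~\ref{lem:one}(i) we can
replace it by a Tutte linkage of this disc.

Do this for all pockets at $a'$. Each triangle of the fan that was not used is
a pocket by itself.
\end{proof}

\begin{lemma}\label{lem:disc}
Suppose that an instance in a disc has three soft corners $L,M,R$ and a linkage
with a distinguished path $P_0$. Suppose that every other path separates one of
$L,R$ from $P_0$ and from the other two soft corners. Let $\rho$ of them do so
for $R$. If all soft corners are on one side of $P_0$, suppose in addition that
they appear there in the order $M,L,R$, and that every curve from $M$ to $R$
avoiding $L$ has length at least $\rho+2$. Then there is a Tutte linkage with
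the same pairing.
\end{lemma}
\begin{proof}
If $P_0$ is the only path, apply Lemma~\ref{lem:one}. Otherwise, some path
$P\ne P_0$ cuts off a disc that contains $L$ or $R$ and no other corner except
the ends of $P$. Among the paths in this disc with the same ends, let $Q$ cut
off the smallest disc. Every vertex of $Q$ shares a face with the soft corner,
since otherwise a path bypassing this vertex would give a smaller disc.

Peel the resulting fan. The other paths form a linkage of the new instance. If
we peeled at $R$, then $\rho$ drops by one and the lengths in the last
hypothesis drop by at most one. Peeling at $L$ decreases neither. Now use
induction and Lemma~\ref{lem:peel}.
\end{proof}

We mostly use a special case, the \emph{rectangle rule}. Suppose that soft
corners $L$ and $R$ divide the terminals of a disc into two groups of $n$, that
there is at most one further soft corner, and that every curve from $L$ to $R$
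has length at least $n$. Then there is a Tutte linkage that joins the two
groups in order. Indeed, Menger's theorem gives a linkage, and we take for
$P_0$ a path next to the region that contains the third soft corner (or a
dummy).

\begin{lemma}\label{lem:annulus}
Suppose that an instance in an annulus has $n\ge1$ terminals on each boundary
component and at most one soft corner. If every closed curve of class $c$ has
length at least $n|c|$, then there is a Tutte linkage whose paths all join the
two boundary components.
\end{lemma}
\begin{proof}
Call the boundary components top and bottom, with the soft corner on the
bottom. In the universal cover, number the gaps on both lines by consecutive
integers, in the same direction. The \emph{gain} of a curve from bottom gap $u$
to top gap $v$ is $v-u$ minus its length.

By hypothesis, deleting a closed subcurve does not decrease the gain. Neither
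does deleting an initial or final part between two gaps $u,u'$ of one line:
closing such a part up along the boundary shows that it has length at least
$|u-u'|$. Hence the maximum gain is attained by a simple curve $\delta$ that
meets the boundary only at its ends. Say $\delta$ runs from $u$ to $v$ and has
length $d$.

Cut along $\delta$. Let $L$ be the bottom end of its left copy and $R$ the top
end of its right copy. These are dummies, except that $L$ is a copy of the soft
corner if $\delta$ starts there. They divide the terminals into two groups of
$n+d$. A curve from $L$ to $R$ runs from gap $u$ to gap $v+n$, so by maximality
it has length at least $n+d$. Apply the rectangle rule, and number its paths
starting from $L$.

The first $n$ paths start at the bottom and the last $n$ end at the top. For
$i\le d$, path $i$ ends at the left copy of the $i$th vertex of $\delta$, and
path $i+n$ starts at its right copy. So the paths glue to the desired linkage.
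\end{proof}

\section{Tutte paths in M\"obius bands}\label{sec:moebius}

We first show that there is a fan to peel, unless the crosscap is too close.

\begin{lemma}\label{lem:fan}
Suppose that a M\"obius instance has only one soft corner $a$, lying in gap
$0$. If every closed curve of class $\pm1$ through $a$ has length at least
$k+1$, then there is a fan at $a$ whose path runs from $s_1$ to $s_{2k}$.
\end{lemma}
\begin{proof}
Pass to the universal cover, a strip, and fix a lift $\tilde a$. Number the
gaps on its boundary line consecutively, with $\tilde a$ in gap $0$. Number the
gaps on the opposite line so that the lifts of $a$ lie in gaps
$\pm k,\pm3k,\dots$.

A curve from $\tilde a$ to a gap $t$ can be continued along the boundary to a
lift of $a$. So by \eqref{star} it has length at least $|t|$. If the gap is on
the opposite line and $|t|\le k$, then our hypothesis improves this to $|t|+1$.

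Let $F$ be the face of the lift of $G-a$ that contains $\tilde a$. By these
bounds, $F$ meets no other gap. A terminal on the frontier of $F$ puts both
adjacent gaps within distance $1$ of $\tilde a$, so it is one of the two
terminals next to $\tilde a$. The frontier does not contain two lifts of one
vertex, since this would give a non-contractible closed curve of length $1$
through $a$. Hence the frontier contains a path between these two terminals,
and this path projects to the path of a fan.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

We use induction on the number of non-corner vertices and, subject to this, on
the number of edges. Let $a$ be the soft corner. By symmetry we may assume that
$g\in\{0,1\}$.

\subsubsection*{Case 1: There is a core of length $k$}

Cut along the core. If it avoids $a$, then we get an annulus with $2k$
terminals on each boundary component, and Lemma~\ref{lem:annulus} applies.

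Otherwise we get a disc with three copies of $a$. Two of them separate
$s_1,\dots,s_{2k}$ from the $2k$ copies of the vertices of the core. A curve
between these two has class $\pm2$ in $\Sigma$, so the rectangle rule applies.

In both situations the linkage preserves the cyclic order, and the two copies
of each vertex are antipodal. Gluing therefore gives pairing $A$.

\subsubsection*{Case 2: There is a non-trivial collar of length $2k$}

Cut along the collar. The upper piece is a smaller M\"obius instance.

If the collar passes through $a$, solve the lower piece by the rectangle rule
and the upper piece by induction, with the same $g$.

Otherwise, solve the lower piece by Lemma~\ref{lem:annulus}. Its paths identify
the gaps of the upper piece with those of $\Sigma$. Put a dummy into the gap
that corresponds to $g$, and apply induction to the upper piece with this gap
prescribed.

\subsubsection*{Preparing the remaining cases}

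Assume that Cases 1 and 2 do not apply. By Lemma~\ref{lem:fan} there is a fan
with path $Q=q_0\dots q_e$, where $q_0=s_1$ and $q_e=s_{2k}$. Let $\Sigma'$ be
the closure of the complement of the fan. Splitting closed curves into simple
ones shows the following.
\begin{itemize}
\item[(P1)] Every closed curve of odd class has length at least $k+1$.
\item[(P2)] Every closed curve of non-zero even class that visits a non-corner
vertex, or lies in $\Sigma'$, has length at least $2k+1$.
\end{itemize}
For (P2), a curve of length at most $2k$ would consist of a trivial collar and
loops of length $0$. But a collar in $\Sigma'$ has the edges of $Q$ in its
lower piece. In particular $e\ge2$, since otherwise the boundary of $\Sigma'$
would yield such a collar.

For $0\le i<j<e$, an \emph{$(i,j)$-arc} is a curve in $\Sigma'$ from $q_i$ to
$q_j$. We close it up through $a$ along the two fan edges, and its class and
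length are those of this closed curve. There is a $(0,e-1)$-arc of class $\pm2$
and length $2k+1$, namely the one through $s_1,\dots,s_{2k},q_{e-1}$. Choose
\[
\text{$j$ minimal such that some $(i,j)$-arc has class $\pm2$ and length at
most $2k+1$.}
\]

\subsubsection*{Case 3: Some $(h,l)$-arc with $l<j$ has class $\pm1$ and length
$k+1$}

By (P1) we may take the closed arc to be simple. Let its vertices be
$a,t_1,\dots,t_{k+1}$, where $t_1=q_h$ and $t_{k+1}=q_l$. Cutting along it
gives a disc with three copies $L,M,R$ of $a$. From $L$ to $R$, the boundary
reads
\[
\begin{array}{ll}
\text{top:}& L,\ w_1,\dots,w_{k+1},\ M,\ w_{k+2},\dots,w_{2k+2},\ R,\\[2pt]
\text{bottom:}& L,\ s_1,\dots,s_{2k},\ R,
\end{array}
\]
where $w_i$ and $w_{k+1+i}$ are the copies of $t_i$. By \eqref{star} and (P1),
\begin{equation}\label{eq:LMR}
\text{curves from $L$ to $R$ have length $\ge2k$, and curves from $M$ to $L$ or
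$R$ have length $\ge k+1$.}
\end{equation}
Put $p=k+g$. We want to join
\[
s_i\text{ to }w_i\ \ (i\le p),\qquad w_{p+1}\text{ to }w_{p+2},\qquad
s_i\text{ to }w_{i+2}\ \ (i>p).
\]
For $g=0$, these paths glue to a path $s_1\dots t_1\dots t_{k+1}\dots s_{2k}$
and to paths from $s_i$ to $s_{i+k-1}$ for $2\le i\le k$. For $g=1$, they glue
to a path $s_1\dots t_1\dots t_2\dots s_2$ and to paths from $s_i$ to
$s_{i+k-1}$ for $3\le i\le k+1$. So the pairing will be $A[g]$.

Suppose that such a linkage exists, and let $P_0$ be its path from $w_{p+1}$ to
$w_{p+2}$. Then Lemma~\ref{lem:disc} makes it Tutte. Its additional hypothesis
is needed only for $g=1$, and there it holds by \eqref{eq:LMR} because
$\rho=k-1$. It remains to check the condition of Theorem~\ref{thm:RS}.

Give the bottom gap after $s_i$ the \emph{level} $i$. Give the top gap after
$w_i$ level $i$ if $i\le p$ (a \emph{left} gap), and level $i-2$ if $i\ge p+2$
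(a \emph{right} gap). The gap of $L$ has level $0$. Only the gap $I$ between
$w_{p+1}$ and $w_{p+2}$ has no level. Two gaps $X,Y\ne I$ are separated by
$|\lev X-\lev Y|$ pairs, while $X$ and $I$ are separated by $1+|\lev X-p|$
pairs. Walking along the boundary has the following lengths:
\[
\begin{array}{ll}
L\text{ to a bottom or left gap }X: & \lev X,\\
\text{a bottom or right gap }X\text{ to }R: & 2k-\lev X,\\
\text{a left gap }X\text{ to }M: & k+1-\lev X,\\
M\text{ to a right gap }X: & \lev X+1-k,\\
M\text{ to }I: & g.
\end{array}
\]

Let $\delta$ be a curve between two gaps, of length $|\delta|$. By the triangle
inequality, we may assume that it meets soft corners only at its ends. We
extend $\delta$ along the boundary and apply \eqref{eq:LMR}.

First suppose that $\delta$ joins $X,Y\ne I$, with $\lev X<\lev Y$. If $Y$ is a
left gap, extend $\delta$ to a curve from $L$ to $M$. If $X$ is a right gap,
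extend it to a curve from $M$ to $R$. Otherwise, extend it to a curve from $L$
to $R$. Each time we get $|\delta|\ge\lev Y-\lev X$.

Now suppose that $\delta$ joins $X$ to $I$. There are four possibilities.
\begin{itemize}
\item $X$ is a bottom or right gap with $\lev X\ge p$. Extending to a curve
from $M$ to $R$ gives $|\delta|\ge1+\lev X-p$.
\item $X$ is any other gap and $g=0$. Then $I$ contains $M$, and extending to
$L$ gives $|\delta|\ge1+p-\lev X$.
\item $g=1$ and $X$ is the left gap of level $p$. Then $X$ contains $M$. Since
$k$ terminals lie between $I$ and $R$ on the top, we get $|\delta|\ge1$.
\item $g=1$ and $\lev X<p$. We need $|\delta|\ge k+2-\lev X$.
\end{itemize}
Suppose that the last inequality fails. Walk from $L$ to $X$, follow $\delta$,
and continue through $w_{k+3},\dots,w_{2k+2}$ to $R$. In $\Sigma$ this is a
closed curve of class $\pm2$ and length at most $2k+1$ that visits $a$ only
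once. It starts in the part of the fan bounded by $q_0\dots q_h$, so its first
vertex on $Q$ is some $q_{i'}$ with $i'\le h$. Its last vertex is $q_l$. Any
passage through a triangle of the fan in between can be moved across the
corresponding edge of $Q$ into $\Sigma'$. We obtain an $(i',l)$-arc of class
$\pm2$ and length at most $2k+1$. Since $l<j$, this contradicts the choice of
$j$.

\subsubsection*{Case 4: None of the above}

Take an $(i,j)$-arc of class $\pm2$ and length at most $2k+1$. By (P2) its
length is exactly $2k+1$. We may assume that it is simple. Indeed, loops of
class $0$ can be deleted. A loop of odd class would leave an arc of odd class,
for a total length of at least $2k+2$ by (P1). A loop of non-zero even class
would already have length at least $2k+1$ by (P2). So the closed arc is a
collar $\gamma$.

We claim that $\gamma$ avoids $q_l$ for $i<l<j$. Otherwise it splits into an
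$(i,l)$-arc and an $(l,j)$-arc, of total length $2k+2$. If their classes are
odd, then both have length $k+1$ and class $\pm1$, and Case~3 applies. If their
classes are even, then one of them has non-zero class and length at most $2k$.
It visits $q_l$, which contradicts (P2).

\paragraph{The lower piece.}
Cut along $\gamma$. The lower piece is a disc with two copies $L,R$ of $a$,
next to $q_i$ and $q_j$ respectively. Declare $q_j$ soft in this piece. Every
curve from $L$ to $R$ then still has length at least $2k$, by \eqref{star} if
it avoids $q_j$ and by (P2) otherwise. The rectangle rule links
$s_1,\dots,s_{2k}$ in order to the vertices $q_i=u_1,u_2,\dots,u_{2k}$ of
$\gamma$ other than $a$ and $q_j$.

\paragraph{The upper piece.}
The upper piece has corners $a,u_1,\dots,u_{2k},q_j$, and it contains the part
of the fan between $q_i$ and $q_j$. Cut off the triangle $aq_{j-1}q_j$, which
will be a pocket, and set the edge $q_{j-1}q_j$ aside. Then peel the fan with
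path $q_i\dots q_{j-1}$. (If $j=i+1$, simply declare $q_i$ soft.) The resulting
instance has corners
\[
q_j,\ a',\ u_2,\dots,u_{2k}
\]
in cyclic order, and only $a'$ is soft.

We check \eqref{star} for this instance. Curves that avoid $a'$ are curves of
$\Sigma$. A simple closed curve through $a'$ comes from a curve in $\Sigma'$
between two vertices $q_h,q_l$ with $i\le h\le l<j$.
\begin{itemize}
\item If $h=l$, then this is a closed curve in $\Sigma'$ that is longer by one.
Now (P1) and (P2) give the required bounds.
\item If $h<l$, then it is an $(h,l)$-arc that is longer by two. For a core,
this arc has length at least $k+2$, since Case~3 does not apply. For a collar,
it has length at least $2k+2$, by the choice of $j$.
\end{itemize}

So we have a M\"obius instance with fewer non-corner vertices. Let $q_j$ play
the role of $s_1$, and $u_2,\dots,u_{2k}$ that of $s_2,\dots,s_{2k}$. The soft
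corner now lies in gap $1$, which equals gap $g$ or is adjacent to it. By
induction there is a Tutte linkage with pairing $A$ or $A[g]$.

Lemma~\ref{lem:peel} adds a path from $q_i$ to $q_{j-1}$. Together with the
edge $q_{j-1}q_j$ and the linkage of the lower piece, this gives the desired
linkage, and Lemma~\ref{lem:main} is proved. \qed

\subsection{Proof of Lemma~\ref{lem:good}}

For $k=1$ there is only one pairing, and Lemma~\ref{lem:main} suffices. For
$k\ge2$, put a dummy $a$ at the given point, say in gap $0$. Peel the fan of
Lemma~\ref{lem:fan}.

A core or collar through the new soft corner gives a closed curve through $a$
that is longer by two. So it has length at least $k-1$ or $2k-2$, respectively.
Hence we have a M\"obius instance with terminals $s_2,\dots,s_{2k-1}$. Apply
Lemma~\ref{lem:main} to it, prescribing the gap between $s_2$ and $s_3$. Then
add a path from $s_1$ to $s_{2k}$ by Lemma~\ref{lem:peel}. The resulting
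pairing is $A[0]$ or $B[0]$. \qed

\subsection{Polynomial time complexity}

Every curve that we need is a shortest curve with prescribed ends and homotopy
class. It can be found by breadth-first search in the vertex--face incidence
graph of the universal cover. These curves visit $O(n)$ vertices, where
$n=|V(G)|$, and all our fundamental groups have polynomial growth. So there are
only polynomially many classes to try, and each search takes polynomial time.

We need not compute $\ell$. If the band obtained from $\lambda$ violates
\eqref{star}, then we have found a splitting curve that is shorter than $2m$.
We replace it for as long as either side has a shorter collar, or the first
side has a non-trivial collar of the same length. These are the only properties
of the curve that Section~\ref{sec:reduction} uses.

Lemmas~\ref{lem:main} and~\ref{lem:disc} each make at most one recursive call
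to themselves, on a smaller instance. Each use of Lemma~\ref{lem:peel} calls
Lemma~\ref{lem:one} at most once per pocket. Theorem~\ref{thm:plane} and
Theorem~\ref{thm:RS} both have polynomial-time algorithms
\cite{BK19,SS18,RS86}. This completes the proof of Theorem~\ref{thm:tutte}.

\section{Applications}

Together with \cite{TY94} and the example $K_{4,5}$, Theorem~\ref{thm:ham}
completes the picture for non-orientable surfaces.

\begin{corollary}
All 4-connected graphs on the surface with $h\ge1$ crosscaps are Hamiltonian if
and only if $h\le2$.
\end{corollary}

A crossing can be replaced by a crosscap. So Theorem~\ref{thm:ham} also
contains the theorem of Ozeki and Zamfirescu \cite{OZ18} that 4-connected
graphs with crossing number at most two are Hamiltonian.

A 3-connected graph is \emph{essentially 4-connected} if every separation of
order three has a side with at most one vertex outside the separator.

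\begin{corollary}
Let $G$ be a non-planar, essentially 4-connected graph on $n$ vertices with a
cellular embedding in the Klein bottle. Then $G$ has a cycle $C$ of length at
least $n/3$ that contains an end of every edge.
\end{corollary}
\begin{proof}
Take $C$ from Theorem~\ref{thm:tutte}. A non-empty pocket has three distinct
tips. At least two vertices lie outside it, or else $G$ would be planar. So its
interior contains just one vertex. The $t$ vertices off $C$ are therefore
independent and have degree $3$. Euler's formula gives $3t\le2(t+|C|)$, so
$n\le3|C|$.
\end{proof}

\section{Additional proof details}\label{sec:details}

\subsection{Proof of Lemma~\ref{lem:one}}

It suffices to find a path $P$ from $x$ to $y$ such that every component of
$G-Z$ has at most three neighbours. Indeed, $P$ cuts $\Sigma$ into two discs
with all vertices of $Z$ on their boundaries. For each component, take a thin
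neighbourhood of it and its incident edges, and fill in the holes. This gives a
disc whose tips are the neighbours of the component. Any two such discs are
nested or have disjoint interiors, and we keep the maximal ones. To find $P$,
we may delete loops and subdivide edges, so we assume that $G$ is simple.

\paragraph{Part (i).}
Theorem~\ref{thm:plane}(a) holds for every connected plane graph that has some
path from $x$ to $y$ through $\alpha$. To see this, apply it in each block
along such a path; the vertices where the path enters and leaves a block are on
the outer face of that block.

After adding dummies, we may assume that the corners are $x,a,b,y,d$ in cyclic
order. Add the edge $yb$ along the boundary. In the component of $G-\{a,d\}$
that contains $x$, take a Tutte path from $x$ to $b$ through $yb$, and let $P$
be this path without $b$.

A component of $G-Z$ has at most three neighbours in $V(P)\cup\{b\}$. If it is
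adjacent to $a$ or $d$, then it has at most two such neighbours, since it
reaches the outer face. It cannot be adjacent to both $a$ and $d$, because $P$
separates them.

\paragraph{Part (ii).}
Let $H$ be obtained from $G-\{d_1,d_2,d_3\}$ by adding an edge $xy$ along the
boundary, and let $H_0$ be the block that contains this edge. It is
2-connected, since there is a linkage. Its outer cycle consists of $xy$ and a
path $W$ from $y$ to $x$.

Each component $J$ of $H-V(H_0)$ has at most one neighbour in $H_0$. If it has
one, then it is not adjacent to all of $d_1,d_2,d_3$. Otherwise, following the
outside of $J$ would give a curve of length $1$ from $d_1$ to $d_3$ that avoids
$d_2$.

Say that a vertex of $H_0$ \emph{reaches} $d_i$ if it is adjacent to $d_i$, or
to such a component $J$ that is adjacent to $d_i$. By planarity, these vertices
lie on $W$. Moreover, there are vertices $p_1,p_2$, in this order on $W$, with
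the following property. The vertices before $p_1$ can reach only $d_1$, those
strictly between $p_1$ and $p_2$ only $d_2$, and those after $p_2$ only $d_3$.

By Theorem~\ref{thm:plane}(b), $H_0$ has a Tutte cycle through $xy$, $p_1$ and
$p_2$. Let $P$ be this cycle without the edge $xy$. A component of $G-Z$ that
avoids $H_0$ is one of the components $J$, so it has at most three neighbours.
Every other component has at most three neighbours on $P$. If it is adjacent to
some $d_i$, then it meets $W$ and has at most two neighbours on $P$. By
planarity it meets only one of the three parts of $W-\{p_1,p_2\}$, so it is
adjacent to only one $d_i$. \qed

\subsection{Proof of Lemma~\ref{lem:fit}}

The cases $k\le2$ are immediate, so let $k\ge3$. We may assume that $g=1$, and
we write $i$ for $s_i$. Besides $\{1,2\}$, the pairing $A[1]$ has the pairs
$\{i,i+k-1\}$ for $3\le i\le k+1$. Besides $\{1,2\}$ and $\{3,4\}$, the pairing
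$B[1]$ has the pairs $\{i,i+k-2\}$ for $5\le i\le k+2$.

Contract each pair $\{i,i+k\}$ of $A$ into a vertex $v_i$, with indices modulo
$k$. Then $A[1]$ becomes the cycle $v_1v_2\dots v_k$. The pairing $B[1]$
becomes two paths $v_3v_5\dots$ and $v_4v_6\dots$, which end at $v_1$ and $v_2$
in some order, together with the edges $v_3v_4$ and $v_1v_2$. So both pairings
fit $A$.

Next, $A[1]$ fits $A[k]$. The latter has the pairs $\{k,k+1\}$ and
$\{i,i-k-1\}$ for $k+2\le i\le2k$. Following first $A[1]$ and then $A[k]$ leads
from $i$ to $i-2$, for $3\le i\le k+1$. This gives two paths that start at $k$
and $k+1$, end at $1$ and $2$ in some order, and cover all terminals. The pairs
$\{k,k+1\}$ and $\{1,2\}$ close them into one cycle.

Finally, $B[1]$ fits $A[2]$. Their union contains the path $1,2,3,4$. Replacing
it by the pair $\{1,4\}$ leaves the pairings $A[1]$ and $A$ on the $2k-2$
terminals other than $2$ and $3$, and these fit. \qed

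\section{Outlook}

We have extended Tutte's theorem to the Klein bottle, with a constructive
proof. The argument is built around one-sided curves, and we make no claim
about the torus. Our running time is polynomial, but we have not tried to
optimize it. Can the data structures of \cite{BK19} make it linear?

Euler's formula leaves no room for Hamiltonian cycles on the surface with three
crosscaps, but it does allow Hamiltonian paths. Does every 4-connected graph on
this surface have one? And can Hamiltonicity of 4-connected graphs be decided
in polynomial time on every fixed surface?

\begin{thebibliography}{99}
\bibitem{BK19} T.~Biedl and P.~Kindermann. Finding Tutte paths in linear time.
In \emph{ICALP 2019}. arXiv:1812.04543.
\bibitem{BEGMR95} R.~Brunet, M.~N.~Ellingham, Z.~Gao, A.~Metzlar and
R.~B.~Richter. Spanning planar subgraphs of graphs in the torus and Klein
bottle. \emph{J. Combin. Theory Ser. B} 65, 1995.
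\bibitem{BNN99} R.~Brunet, A.~Nakamoto and S.~Negami. Every 5-connected
triangulation of the Klein bottle is Hamiltonian. \emph{Yokohama Math. J.} 47,
1999.
\bibitem{Ell96} M.~N.~Ellingham. Spanning paths, cycles, trees and walks for
graphs on surfaces. \emph{Congr. Numer.} 115:55--90, 1996.
\bibitem{Gru70} B.~Gr\"unbaum. Polytopes, graphs, and complexes.
\emph{Bull. Amer. Math. Soc.} 76, 1970.
\bibitem{NW73} C.~St.~J.~A.~Nash-Williams. Unexplored and semi-explored
territories in graph theory. In \emph{New Directions in the Theory of Graphs},
Academic Press, 1973.
\bibitem{OZ18} K.~Ozeki and C.~T.~Zamfirescu. Every 4-connected graph with
crossing number 2 is Hamiltonian. \emph{SIAM J. Discrete Math.} 32, 2018.
\bibitem{RS86} N.~Robertson and P.~D.~Seymour. Graph minors. VI. Disjoint paths
across a disc. \emph{J. Combin. Theory Ser. B} 41, 1986.
\bibitem{San96} D.~P.~Sanders. On Hamilton cycles in certain planar graphs.
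\emph{J. Graph Theory} 21, 1996.
\bibitem{SS18} A.~Schmid and J.~M.~Schmidt. Computing Tutte paths. In
\emph{ICALP 2018}. arXiv:1707.05994.
\bibitem{TY94} R.~Thomas and X.~Yu. 4-connected projective-planar graphs are
Hamiltonian. \emph{J. Combin. Theory Ser. B} 62, 1994.
\bibitem{TY97} R.~Thomas and X.~Yu. Five-connected toroidal graphs are
Hamiltonian. \emph{J. Combin. Theory Ser. B} 69, 1997.
\bibitem{TYZ05} R.~Thomas, X.~Yu and W.~Zang. Hamilton paths in toroidal
graphs. \emph{J. Combin. Theory Ser. B} 94, 2005.
\bibitem{Tho83} C.~Thomassen. A theorem on paths in planar graphs.
\emph{J. Graph Theory} 7, 1983.
\bibitem{Tutte56} W.~T.~Tutte. A theorem on planar graphs.
\emph{Trans. Amer. Math. Soc.} 82, 1956.
\bibitem{Tutte77} W.~T.~Tutte. Bridges and Hamiltonian circuits in planar
graphs. \emph{Aequationes Math.} 15, 1977.
\end{thebibliography}

\end{document}
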